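\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Rcc}{\mathsf{R}}
\newcommand{\Rdt}{\mathsf{R}^{\mathsf{dt}}}
\newcommand{\nR}{\mathsf{noisyR}}
\newcommand{\IC}{\mathsf{IC}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\adv}{\mathsf{adv}}
\newcommand{\pub}{\mathsf{pub}}

\title{Lifting Theorems for Arbitrary Gadgets via Marginal Advantage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a randomized query-to-communication lifting theorem that holds for every outer problem and every gadget. If $g$ has information complexity $I$ and $f$ is a search problem on $n$ bits, then $f\circ g^n$ requires $\Omega(\nR(f)\cdot I)-n\log(nI)$ bits of communication, where $\nR$ is the noisy query complexity of Ben-David and Blais. For every $f$ of linear query complexity, we obtain the lifting conjecture of Chattopadhyay, Filmus, Koroth, Meir and Pitassi, at the conjectured threshold $I=\Omega(\log n)$.
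\end{abstract}

\tableofcontents

\section{Introduction}

Suppose that each input bit of a problem is the output of a two-party computation. Can the parties do better than computing the bits that they need, one by one? A theorem saying that they cannot is called a \emph{lifting theorem}. We prove one for randomized communication that makes no structural assumption about the problem or about the two-party computation. The proof is organized around a quantity that we call the \emph{marginal advantage} of a protocol.

Lifting theorems have led to lower bounds for monotone circuits \cite{RM}, proof systems \cite{GGKS} and linear programs \cite{CLRS}. In these applications the two-party computation, called the \emph{gadget}, can be chosen to suit the proof. Direct sum theorems and XOR lemmas make the opposite trade: they allow every gadget, but they fix the outer problem. We want both kinds of generality at once.

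Let $f$ be a search problem with inputs in $\{\pm1\}^n$, where $n\geq 2$. This includes partial Boolean functions. Let $g$ be a possibly partial function from a finite set $\mathcal X\times\mathcal Y$ to $\{\pm 1\}$. In the problem $f\circ g^n$, Alice holds $x\in\mathcal X^n$, Bob holds $y\in\mathcal Y^n$, and Bob must find a solution of $f$ on the input
\[
z=(g(x_1y_1),\dotsc,g(x_ny_n)).
\]
We write $\Rcc(f\circ g^n)$ for the public-coin communication complexity of this problem, and $\Rdt(f)$ for the least worst-case expected number of queries that suffices to solve $f$. Both allow error $1/3$. The \emph{information complexity} of the gadget is
\[
\IC(g)=\sup_\mu\ \inf_\tau\ \I(M:X\mid Y)+\I(M:Y\mid X).
\]
Here $XY$ is drawn from a distribution $\mu$ on the domain of $g$, and $M$ is the transcript of a protocol $\tau$ that computes $g$ with error at most $1/10$ under $\mu$.\footnote{By Braverman's minimax theorem \cite{Br}, $\IC(g)$ is at least a constant times the prior-free information complexity with error $1/3$. So our lower bounds hold for that measure too.}

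Chattopadhyay, Filmus, Koroth, Meir and Pitassi \cite{CFKMP} conjectured that a gadget lifts as soon as its information complexity is large. In the form stated in \cite{MM}, the conjecture says that for some constant $c$,
\begin{equation}\label{eq:conj}
\IC(g)\geq c\log n\quad\Longrightarrow\quad \Rcc(f\circ g^n)\geq\Omega\big(\Rdt(f)\cdot\IC(g)\big).
\end{equation}
A theorem that covers partial gadgets has to allow for protocols that get a faint signal about each $z_i$ at a discount. Ben-David and Blais \cite{BB1} introduced a model for this. A \emph{noisy query} to $z_i$ of strength $\gamma\in[0,1]$ returns a fresh random sign with mean $\gamma z_i$, and costs $\gamma^2$. Let $\nR(f)$ be the infimum of the worst-case expected cost of solving $f$ with error $1/3$ by adaptive noisy queries. Our main result is:

\begin{theorem}\label{thm:main}
There is a universal constant $\kappa>0$ such that for every $f$, and every $g$ with $\IC(g)\geq 2$,
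\[
\Rcc(f\circ g^n)\geq\kappa\cdot\nR(f)\cdot\IC(g)-n\log\big(n\cdot\IC(g)\big).
\]
\end{theorem}

The same proof gives a bound in terms of ordinary queries:

\begin{theorem}\label{thm:exact}
There is a universal constant $\kappa>0$ such that for every $f$, and every $g$ with $\IC(g)\geq 2$,
\[
\Rcc(f\circ g^n)\geq\kappa\cdot\frac{\Rdt(f)^2}{n}\cdot\IC(g)-n\log\big(n\cdot\IC(g)\big).
\]
\end{theorem}

Theorem~\ref{thm:exact} proves \eqref{eq:conj} whenever $\Rdt(f)=\Omega(n)$. This includes majority and all other non-constant total symmetric functions. Theorem~\ref{thm:main} proves \eqref{eq:conj} for general $f$, with $\nR$ in place of $\Rdt$, once $\IC(g)\geq cn\log n$. That replacement cannot be avoided for partial gadgets. We do not prove \eqref{eq:conj} as literally stated for outer problems of sublinear complexity.

The most general randomized lifting theorem that we know of is due to Manor and Meir \cite{MM}. It applies to gadgets of polynomially small discrepancy, and gains a factor of $\log(1/\mathrm{disc}(g))$, which can be exponentially smaller than $\IC(g)$. We first explain how our proof grows out of earlier work, and then derive both theorems in Section~\ref{sec:using}.

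\subsection{From XOR lemmas to lifting theorems}

We turn a protocol for $f\circ g^n$ into an algorithm for $f$ in three steps.
\begin{description}
\item[Step 1] Every gadget has a pair of distributions on which each unit of advantage costs about $\IC(g)$ bits of information; see Theorem~\ref{thm:hard}.
\item[Step 2] Every protocol can be simulated exactly by noisy queries, at a cost governed by its marginal advantages; see Theorem~\ref{thm:sim}(i).
\item[Step 3] The information spent on the coordinates adds up to little more than the communication; see Theorem~\ref{thm:sim}(ii).
\end{description}

The first lifting theorem, by Raz and McKenzie \cite{RM}, was deterministic and used the index gadget. G\"o\"os, Pitassi and Watson \cite{GPW} proved the randomized version by sampling the transcript of the protocol with a few queries to $z$, and we have the same goal. Their method was extended to gadgets of small discrepancy in \cite{CFKMP,MM}. These proofs keep the unqueried bits almost exactly uniform inside the current rectangle. This is too much to ask of a gadget like disjointness or Gap-Hamming, where a short protocol already has a noticeable advantage. For deterministic protocols, Iyer \cite{Iy} handles arbitrary gadgets, with a bound in terms of the sensitivity of $f$.

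Information theory copes well with arbitrary gadgets. Building on \cite{Razb,BJKS}, Barak, Braverman, Chen and Rao \cite{BBCR} embedded one copy of $g$ in coordinate $i$ by making $x_{<i}$ and $y_{>i}$ public, and showed that the resulting information costs add up. This led to strong composition theorems for a few outer functions: the identity \cite{BBCR}, parity \cite{SY25,Sh} and gap-majority \cite{SY26}. For those functions the known results are sharper than ours in the lower order terms, and they bound information as well as communication. Recently, Sawettamalya \cite{Sa} proved weaker composition theorems for more general outer functions, using quantities such as their influences.

In query complexity the picture is complete. Gavinsky, Lee, Santha and Sanyal \cite{GLSS} showed that perfect composition fails for relations. Ben-David and Blais \cite{BB1} then proved that $\Rdt(f\circ g^n)=\Omega(\nR(f)\cdot\Rdt(g))$, and that gap-majority attains this bound. They used hard distributions on which cost is proportional to squared Hellinger distance \cite{BB2}. Their simulation relies on the fact that each query touches one copy of $g$. A message can depend on all copies at once, and this is the obstacle that we need to overcome.

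We take the way around it from the XOR lemma of Iyer and Rao \cite{IR}, which builds on work of Yu \cite{Yu}. Their \emph{marginal information} weighs information against advantage, instead of bounding either alone. To split it between two coordinates, they condition on $x_1$, $y_2$ and the transcript. Under this conditioning the information is a sum and the advantage is a product. The advantage seen under the conditioning need not be visible in the smaller protocol. They repair this by sorting it into buckets according to its logarithm, which is cheap because there are few buckets.

We make this repair while the protocol is running, and use it to replace a gadget by an oracle. The quantities involved are the following.

\begin{definition}\label{def:adv}
A \emph{pair} for $g$ consists of distributions $\mu_+$ on $g^{-1}(1)$ and $\mu_-$ on $g^{-1}(-1)$. Let $\tau$ be a protocol on $\mathcal X\times\mathcal Y$ whose transcript, including the public coins, is $M$. For a sign $b$, define
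\[
\I_b(\tau)=\I(M:X\mid Y)+\I(M:Y\mid X),\qquad\text{where } XY\sim\mu_b.
\]
When $Z$ is a uniform sign and $XY\sim\mu_Z$, define
\[
\adv(\tau)=\E\Big[\E[Z\mid YM]^2\Big].
\]
\end{definition}

For $z\in\{\pm1\}^n$, write $\mu_z=\mu_{z_1}\times\dotsb\times\mu_{z_n}$. The \emph{marginal advantage} of a protocol on coordinate $i$ at $z$ is
\[
\E\Big[\E[Z_i\mid X_{<i}Y_{\geq i}M]^2\Big],
\]
where $Z_i$ is uniform and the other bits are fixed to their values in $z$.

Here is how we use it. Once $y_n$ is public, Alice can forget $x_n$. She tracks what an observer who sees $x_{<n}$, $y_n$ and the transcript believes about $z_n$, and generates her messages from a noisy copy of $z_n$. Each time the observer's bias reaches a new power of two, she publicly requests a better copy. These requests are the buckets. The result is a slightly longer protocol with one gadget fewer, so we can repeat the argument until no gadgets remain.

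We prove two statements to carry this out.
\begin{enumerate}
\item Section~\ref{sec:hard} handles Step 1.

\begin{theorem}\label{thm:hard}
There is a universal constant $\Delta$ such that every $g$ with $\IC(g)\geq2$ has a pair $\mu_+,\mu_-$ with the following property. If $N\geq\IC(g)$ is an integer and $\tau$ communicates at most $N$ bits, then for each sign $b$,
\[
\IC(g)\cdot\adv(\tau)\leq\Delta\cdot\big(\I_b(\tau)+\log N\big).
\]
\end{theorem}

It is important that the bound holds for each $b$ separately, because Step 3 only controls the information under the actual value of $z_i$.

\item Sections~\ref{sec:sample}, \ref{sec:remove} and \ref{sec:subadd} handle Steps 2 and 3.

\begin{theorem}\label{thm:sim}
Let $\mu_+,\mu_-$ be a pair, let $\pi$ be a deterministic $C$-bit protocol on $\mathcal X^n\times\mathcal Y^n$, and let $\theta=2^{-K}$ for an integer $K\geq0$. There is a noisy query algorithm that, on every $z$, outputs $y$ and the transcript of $\pi$ with exactly the joint distribution that they have when $xy\sim\mu_z$.

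Moreover, for every $z$ there are protocols $\tau_1,\dotsc,\tau_n$ on $\mathcal X\times\mathcal Y$, each communicating at most $O(C+(K+1)n\log n)$ bits, such that for $A=\sum_i\adv(\tau_i)$:
\begin{enumerate}
\item[(i)] The expected cost of the algorithm on $z$ is $O(n\theta^2+A)$. The algorithm can also be run with $O\big(\sqrt{n(n\theta^2+A)}\big)$ ordinary queries in expectation.
\item[(ii)] $\sum_i\I_{z_i}(\tau_i)\leq O\big(C+(n+A/\theta^2)\log n\big)$.
\end{enumerate}
\end{theorem}

The term $A/\theta^2$ pays for the requests. So the advantage is bounded by the information, and the information is bounded in part by the advantage. We choose $\theta$ so that this feedback is a contraction.
\end{enumerate}

\subsection{Using marginal advantage to prove lifting theorems}\label{sec:using}

We now prove Theorems~\ref{thm:main} and \ref{thm:exact}. Set $T=\IC(g)$, $L=\log(nT)$ and $C=\Rcc(f\circ g^n)$. It is enough to show that
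\begin{equation}\label{eq:goal}
\nR(f)\leq O\Big(\frac{C+nL}{T}\Big),\qquad \Rdt(f)^2\leq O\Big(n\cdot\frac{C+nL}{T}\Big).
\end{equation}
Let $\Lambda\geq1$ be a large constant. Since $\nR(f)\leq\Rdt(f)\leq n$, both bounds are trivial if $C\geq nT$ or $T\leq4\Lambda L$. Otherwise, choose $\theta=2^{-K}$ with $\Lambda L/T\leq\theta^2\leq4\Lambda L/T$. Note that $0\leq K\leq\log T$.

Take the pair of Theorem~\ref{thm:hard}. Our algorithm samples the public coins of an optimal protocol for $f\circ g^n$, which leaves a deterministic protocol $\pi$. It then runs the simulation of Theorem~\ref{thm:sim} and outputs what Bob would output. The simulation is exact, so the error is at most $1/3$ on every $z$.

To bound the cost, fix $\pi$ and $z$. Each $\tau_i$ communicates at most $(nT)^{O(1)}$ bits, so Theorem~\ref{thm:hard} applies with $\log N=O(L)$. Sum it over $i$, with $b=z_i$, and use Theorem~\ref{thm:sim}(ii):
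\[
TA\leq O\Big(\sum_i\I_{z_i}(\tau_i)+nL\Big)\leq O\Big(C+nL+\frac{AL}{\theta^2}\Big)\leq O\Big(C+nL+\frac{TA}{\Lambda}\Big).
\]
The hidden constants do not depend on $\Lambda$. For $\Lambda$ large enough, the last term is at most $TA/2$, and so $A\leq O((C+nL)/T)$. We also have $n\theta^2\leq O(nL/T)$. Theorem~\ref{thm:sim}(i) now gives \eqref{eq:goal}, which proves both theorems.

The additive term is absorbed in the following two situations.

\begin{corollary}
For every $\epsilon>0$ there is a $c>0$ such that if $\Rdt(f)\geq\epsilon n$ and $\IC(g)\geq c\log n$, then $\Rcc(f\circ g^n)\geq(\kappa\epsilon^2/2)\cdot n\cdot\IC(g)$.
\end{corollary}

\begin{corollary}
For every $\epsilon>0$ there is a $c>0$ such that if $\nR(f)\geq\epsilon$ and $\IC(g)\geq cn\log n$, then $\Rcc(f\circ g^n)\geq(\kappa/2)\cdot\nR(f)\cdot\IC(g)$.
\end{corollary}

The example of \cite{GLSS} shows that the main terms have the right form. For $10\sqrt n\leq q\leq n/10$, let $f$ ask for a string that agrees with $z$ in at least $n/2+q$ positions. Then $\Rdt(f)=\Theta(q)$. Let $g$ be Gap-Hamming on $\ell\geq(n/q)^2$ bits, so that $\IC(g)=\Theta(\ell)$ by \cite{KLLRX}. The players can guess each $z_i$ with bias at least $4q/n$ by comparing $O(\ell q^2/n^2)$ random positions. This solves $f\circ g^n$ with $O(\ell q^2/n)$ bits, matching the main term of Theorem~\ref{thm:exact}. In particular, $\nR$ cannot be replaced by $\Rdt$ in Theorem~\ref{thm:main}. We do not know whether the additive term is necessary. Because of it, Theorem~\ref{thm:main} says nothing when $\nR(f)\cdot\IC(g)\leq n\log n$.

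It remains to prove Theorems~\ref{thm:hard} and \ref{thm:sim}. After some preliminaries, we prove the first in Section~\ref{sec:hard}. Section~\ref{sec:sample} shows how to generate a stream of bits from noisy queries to one sign. Section~\ref{sec:remove} uses this to build the algorithm, and Section~\ref{sec:subadd} bounds the information.

\section{Preliminaries}

Logarithms have base $2$, and $O(\cdot)$ hides universal constants. We write $xy$ for the pair $(x,y)$, and $(t)_+$ for $\max\{t,0\}$. A private-coin protocol is a finite binary tree in which the owner of each node sends $1$ with a probability determined by their input. A public-coin protocol is a distribution on private-coin protocols.

Let $\D(p\|q)$ be the divergence between bits with means $p$ and $q$. We use the standard bounds
\begin{equation}\label{eq:div}
2(p-q)^2\leq\D(p\|q)\leq\frac{2(p-q)^2}{q(1-q)},\qquad \D(p\|q)\leq p\log\frac1q+(1-p)\log\frac1{1-q}.
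\end{equation}

\begin{proposition}\label{prop:predict}
Let $p_t$ be the probability that the $t$-th bit of a protocol is $1$, given the sender's input, the public coins and the earlier bits. Let $q_t$ be any prediction of this bit computed from the receiver's input, the public coins and the earlier bits. Under every input distribution,
\[
\I(M:X\mid Y)+\I(M:Y\mid X)\leq\E\Big[\sum_t\D(p_t\|q_t)\Big].
\]
Equality holds when $q_t$ is the true conditional probability given the receiver's view.
\end{proposition}
\begin{proof}
The case of equality is the chain rule, since a bit reveals nothing to its sender. Any other prediction adds the expected divergence between the true conditional probability and $q_t$, which is non-negative.
\end{proof}

The Hellinger distance $h(P,Q)=\|\sqrt P-\sqrt Q\|_2$ is a metric. Suppose that $Z$ is a uniform sign, and that $M$ has distribution $P_Z$ given $Z$. Then $\E[\E[Z\mid M]^2]=\frac12\sum_m\frac{(P_+(m)-P_-(m))^2}{P_+(m)+P_-(m)}$, and so
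\begin{equation}\label{eq:hell}
\tfrac12h(P_+,P_-)^2\leq\E\big[\E[Z\mid M]^2\big]\leq h(P_+,P_-)^2.
\end{equation}
In the setting of Definition~\ref{def:adv}, we write $\pub(\tau)=\E[\E[Z\mid M]^2]$ for the advantage of an observer who sees only the transcript. Each of $\pub(\tau)$, $\adv(\tau)$ and $\I_b(\tau)$ is the average of its values over the public coins. So it is enough to prove a linear inequality between them for private-coin protocols.

\section{Advantage costs information}\label{sec:hard}

This section proves Theorem~\ref{thm:hard}. Let $T=\IC(g)$. We may assume that $T\geq10$, since $\adv(\tau)\leq1$. We begin with a weaker statement, which charges for the information under both distributions. It is an information version of the hard distributions of \cite{BB2}.

\begin{lemma}\label{lem:two}
There is a pair such that every protocol $\tau$ satisfies
\[
T\cdot\pub(\tau)\leq100\,\big(\I_+(\tau)+\I_-(\tau)+1\big).
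\]
\end{lemma}
\begin{proof}
Suppose not. Then every pair has a private-coin protocol $\tau$ with
\begin{equation}\label{eq:cheap}
\I_+(\tau)+\I_-(\tau)+1<\frac T{100}\cdot\pub(\tau).
\end{equation}
Let $XY$ be drawn from any distribution on the domain of $g$, and let $Z=g(XY)$. We compute $Z$ in rounds. Let $\lambda$ be the expectation of $Z$ given the transcript so far. If $|\lambda|\geq0.9$, or if $\lceil12T\rceil$ rounds have been played, the players stop and output the sign of $\lambda$. Otherwise, conditioning the inputs on the transcript and on $Z=\pm1$ gives a pair, and they run the protocol \eqref{eq:cheap} for this pair.

Consider a round that runs $\tau$. Let $\beta$ be the posterior mean of $Z$ that its transcript would give under a uniform prior. By Bayes' rule, the actual probability of this transcript is $1+\lambda\beta$ times its probability under the uniform prior, and the new mean is $\lambda'=(\lambda+\beta)/(1+\lambda\beta)$. Therefore
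\[
\E\big[(\lambda'-\lambda)^2\big]=(1-\lambda^2)^2\cdot\E_{\text{uniform prior}}\Big[\frac{\beta^2}{1+\lambda\beta}\Big]\geq\frac{\pub(\tau)}{56}.
\]
The means form a martingale in $[-1,1]$, so the sum of $\pub(\tau)$ over the rounds has expectation at most $56$. By \eqref{eq:cheap},
\[
\E\Big[\sum_{\text{rounds}}\big(\I_+(\tau)+\I_-(\tau)+1\big)\Big]\leq0.56\,T.
\]
In particular, the limit on the rounds is reached with probability less than $1/20$. Hence the error is at most $1/10$. The chain rule shows that the whole transcript $M$ satisfies $\I(M:X\mid YZ)+\I(M:Y\mid XZ)\leq0.56\,T$. Removing $Z$ from the conditioning increases each term by at most $1$. So $\IC(g)\leq0.56\,T+2<T$, a contradiction.
\end{proof}

Fix this pair from now on. We next show that the information under one distribution suffices. The idea is to stop a protocol once it has revealed too much. Such an \emph{information odometer} was invented by Braverman and Weinstein \cite{BW}, and was used for a similar purpose in \cite{GJPW}. We give a direct construction of the version that we need.

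\begin{lemma}\label{lem:one}
If $\tau$ communicates at most $N$ bits and $N\geq T$, then for each sign $b$,
\[
T\cdot\pub(\tau)\leq O\big(\I_b(\tau)+\log N\big).
\]
\end{lemma}
\begin{proof}
We may assume that $\tau$ has no public coins. Let $\Gamma$ be a large constant, and set $\alpha=\Gamma/T$. If $\alpha\log N>1$, the lemma holds because $\pub(\tau)\leq1$. So assume that $\alpha\log N\leq1$.

First we smooth $\tau$. Before sending a bit, the sender sends $O(\log N)$ independent \emph{noisy copies} of it, each correct with probability $2/3$. We use enough copies that their majority is wrong with probability at most $1/N$. The copies are a randomized function of the old transcript, so $\pub(\tau)$ and $\I_b(\tau)$ do not change. From here on $\tau$ denotes the smoothed protocol, with each bit sampled afresh according to its conditional probability given the sender's input and the past.

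Suppose that the $t$-th bit is a noisy copy. Let $p_t$ be the sender's probability for it. Let $q_t$ be the conditional probability given the receiver's view when the inputs come from $\mu_b$, or $1/2$ if that view is impossible under $\mu_b$. Then $p_t,q_t\in[1/3,2/3]$. Put $d_t=|p_t-q_t|$.

Define a protocol $\tau'$ that runs $\tau$ and sometimes performs a \emph{test}. Just before each noisy copy, public coins call for a test with probability $\alpha$. The test is as follows.
\begin{enumerate}
\item The players publicly sample a uniform sign $\xi$ and a uniform $u\in[-1,1]$.
\item The sender sends a bit $e$ with mean $(\xi p_t-u)_+/2$.
\item The receiver announces whether $e=1$ and $u\geq\xi q_t$. If so, the test \emph{fires} and the protocol ends.
\end{enumerate}
Only one value of $\xi$ can make the test fire, so a test fires with probability
\[
\frac12\cdot\frac12\int_0^{d_t}\frac s2\,ds=\frac{d_t^2}{16}.
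\]
For a sign $a$, let $c_a$ be the probability that some test fires when the inputs come from $\mu_a$. Let $S_a$ be the expectation of $\sum_td_t^2$ under $\mu_a$, where the sum is over the noisy copies whose turn is reached in $\tau'$. Then $c_a=\alpha S_a/16$. By Proposition~\ref{prop:predict} and \eqref{eq:div} we have $S_b\leq\I_b(\tau)$, and so
\begin{equation}\label{eq:cb}
c_b\leq\alpha\cdot\I_b(\tau).
\end{equation}

\begin{claim}\label{claim:odo}
For both signs $a$, we have $\I_a(\tau')\leq O(c_a/\alpha+\log N)$, with a constant that does not depend on $\Gamma$.
\end{claim}

We prove the claim at the end of the section. Let $P_a$ be the distribution of the transcript of $\tau$ under $\mu_a$. Let $P'_a$ be the distribution of the variable that equals this transcript if no test fires, and equals $\bot$ otherwise. This variable is determined by the transcript of $\tau'$. Write $h'=h(P'_+,P'_-)$.

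Looking only at $\bot$ shows that $|\sqrt{c_+}-\sqrt{c_-}|\leq h'$, and hence $c_{-b}\leq2c_b+2h'^2$. Apply \eqref{eq:hell}, Lemma~\ref{lem:two}, Claim~\ref{claim:odo} and \eqref{eq:cb} to obtain
\[
Th'^2\leq2T\cdot\pub(\tau')\leq O\Big(\frac{c_++c_-}{\alpha}+\log N\Big)\leq O\Big(\I_b(\tau)+\frac{Th'^2}{\Gamma}+\log N\Big).
\]
For $\Gamma$ large enough, this gives $Th'^2\leq O(\I_b(\tau)+\log N)$.

Finally, $P'_a(m)\leq P_a(m)$ for every $m\neq\bot$, which implies $h(P_a,P'_a)^2\leq2c_a$. By \eqref{eq:hell} and the triangle inequality,
\[
\pub(\tau)\leq\big(h'+\sqrt{2c_+}+\sqrt{2c_-}\big)^2\leq O(h'^2+c_b).
\]
The lemma follows from \eqref{eq:cb} and the bound on $h'$.
\end{proof}

We can now prove Theorem~\ref{thm:hard}. At the end of $\tau$, let Bob send $\beta=\E[Z\mid YM]$ rounded down to a multiple of $1/N$. Call the new protocol $\tau^*$, and its transcript $M^*$. The extra message adds $O(\log N)$ to the communication and to $\I_b$. Since $M^*$ is a function of $YM$, we have $\E[Z\mid M^*]=\E[\beta\mid M^*]$, which is within $1/N$ of $\beta$. Thus $\adv(\tau)\leq2\pub(\tau^*)+2/N^2$. Applying Lemma~\ref{lem:one} to $\tau^*$ proves the theorem.

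\begin{proof}[Proof of Claim~\ref{claim:odo}]
Set $\eta=1/(10N^2)$. We use Proposition~\ref{prop:predict} and \eqref{eq:div}, with a prediction for each of the four kinds of bits.

A noisy copy is predicted by $q_t$. This costs $O(d_t^2)$, for a total of $O(S_a)$.

An original bit is predicted to equal the majority of its copies, with confidence $1-\eta$. Its expected cost is at most $\frac1N\log\frac1\eta+2\eta$. There are at most $N$ such bits, for a total of $O(\log N)$.

The bit $e$ is predicted by $r+\eta$, where $r=(\xi q_t-u)_+/2$. Note that $r+\eta\leq0.9$, and that the mean of $e$ is within $d_t/2$ of $r$. When $r>0$ the cost is $O(d_t^2/(r+\eta)+\eta)$. Averaged over $u$, this contributes
\[
O\Big(d_t^2\int_0^1\frac{dr}{r+\eta}+\eta\Big)=O(d_t^2\log N+\eta).
\]
When $r=0$, the mean of $e$ is the conditional probability that the test fires. The cost is at most this mean times $\log\frac1\eta$, plus $2\eta$. On average this is again $O(d_t^2\log N+\eta)$.

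The receiver's announcement is predicted to report a firing with probability $\eta$. Its expected cost is at most $\frac{d_t^2}{16}\log\frac1\eta+2\eta$.

There are $O(N\log N)$ opportunities for a test, and each is taken with probability $\alpha$. So all tests together cost $O(\alpha S_a\log N+1)\leq O(S_a+1)$. The claim follows because $S_a=16c_a/\alpha$.
\end{proof}

\section{Sampling with noisy queries}\label{sec:sample}

In this section $z$ is a single sign. Ben-David and Blais \cite{BB1} showed how to draw a sample from one of two distributions, selected by $z$, using noisy queries. We need to do this online, and with very few queries, because every query will be announced in a protocol. Our construction is a discrete form of Skorokhod embedding.

Let $\theta_k=2^{k-K}$ for $k=0,\dotsc,K$, so that $\theta_0=\theta$. The \emph{ladder} of $z$ is the sequence of signs $s_0,\dotsc,s_K$ in which $s_K=z$, and each $s_{k-1}$ is obtained by flipping $s_k$ with probability $1/4$. So $s_k$ has mean $\theta_kz$. By Bayes' rule,
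\begin{equation}\label{eq:ladder}
\Pr[s_k=\sigma\mid s_0,\dotsc,s_{k-1},z]=\frac{1+\sigma s_{k-1}/2}{2}\cdot\frac{1+\theta_k\sigma z}{1+\theta_{k-1}s_{k-1}z}.
\end{equation}

\begin{lemma}\label{lem:ladder}
The ladder can be sampled in the order $s_0,s_1,\dotsc$, using one noisy query of strength at most $4\theta_k$ to obtain $s_k$.
\end{lemma}
\begin{proof}
The sign $s_0$ is the answer to a query of strength $\theta_0$. If $4\theta_k\geq1$, we query $z$ exactly and use \eqref{eq:ladder}. Otherwise $\theta_{k-1}\leq1/16$, and by \eqref{eq:ladder} the probability that $s_k=s_{k-1}$ is within $\theta_{k-1}$ of $3/4$ for both values of $z$. Write it as $a+dz$, where $|a-3/4|\leq1/16$ and $|d|\leq\theta_{k-1}$. Make a query of strength $4\theta_k=8\theta_{k-1}$. If the answer is $\zeta$, set $s_k=s_{k-1}$ with probability $a+d\zeta/(8\theta_{k-1})$. This number lies in $[0,1]$ and has the right expectation.
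\end{proof}

A \emph{source} is a random string of bits $o_1\dotsm o_J$ whose distribution $P_z$ depends on $z$. Let $\beta_t=\E[Z\mid o_{\leq t}]$, where $Z$ is uniform, and call $\E[\beta_J^2]$ the advantage of the source. Let $r_+$ and $r_-$ denote the probabilities that the next bit is $1$ given the past, under $P_+$ and $P_-$. If the past is impossible under one of the two distributions, we set $r_+=r_-$.

\begin{lemma}\label{lem:sampler}
There is a \emph{sampler} that reads the ladder of $z$ in order and generates the bits of a source one at a time, with the following properties.
\begin{enumerate}
\item[(a)] Between bits, its state consists of $\beta_t$ and the signs read so far. To generate a bit it needs only its state and the numbers $r_+,r_-$. If $r_+=r_-$, it flips a coin with this mean and leaves its state unchanged.
\item[(b)] For each $z$, its output has distribution $P_z$.
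\item[(c)] For each $z$, if $s_k$ is the last sign that it reads, then $\E[\theta_k^2]\leq\theta^2+32\,\E[\beta_J^2]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sampler keeps a level $k$ and a number $\beta$. It starts with $k=0$ and $\beta=0$, and reads $s_0$. When $r_+=r_-$ it acts as in (a). When $r_+\neq r_-$, it uses Bayes' rule to compute the posterior means $\beta^0,\beta^1$ that follow the two values of the next bit. The current $\beta$ lies strictly between them. It then repeats these steps until it outputs a bit.
\begin{enumerate}
\item For $o\in\{0,1\}$, let $c^o$ be the point of $[-\theta_k,\theta_k]$ nearest to $\beta^o$. Let $w^0,w^1\geq0$ satisfy $w^0+w^1=1$ and $w^0c^0+w^1c^1=\beta$.
\item Choose $o$ with probability $\displaystyle w^o\cdot\frac{1+c^os_k/\theta_k}{1+\beta s_k/\theta_k}$, and set $\beta=c^o$.
\item If $|\beta|=\theta_k$ and $k<K$, increase $k$ by one and read the next sign.
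\item If $\beta=\beta^o$, output $o$.
\end{enumerate}
Each iteration begins with $|\beta|<\theta_k$ and with $\beta$ strictly between $\beta^0$ and $\beta^1$. So the weights exist, and the probabilities in step 2 are non-negative and sum to $1$. An iteration that does not output a bit increases $k$, so the loop ends. This establishes (a).

Call the sequence $v$ of all choices of $o$ made so far, including the plain coin flips, a \emph{path}. It determines $k$ and $\beta$. Let $w(v)$ be the product of the corresponding weights $w^o$, where a coin flip contributes its probability. Then $w$ is a probability distribution on complete paths, and $\beta$ is a martingale under $w$. We claim that at all times
\begin{equation}\label{eq:inv}
\Pr[v,\ s_k=\sigma\mid z]=w(v)\cdot\frac{1+\beta\sigma/\theta_k}{2}\cdot(1+\theta_k\sigma z).
\end{equation}
This is true at the start, and it is plainly preserved by coin flips and by step 2. Suppose that step 3 is triggered with $\beta=\sigma\theta_k$. Then \eqref{eq:inv} shows that $s_k=\sigma$, and that $\Pr[v\mid z]=w(v)(1+\theta_k\sigma z)$. The path has depended only on $s_0,\dotsc,s_k$, so \eqref{eq:ladder} gives
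\[
\Pr[v,\ s_{k+1}=\sigma'\mid z]=w(v)\cdot\frac{1+\sigma\sigma'/2}{2}\cdot(1+\theta_{k+1}\sigma'z).
\]
This is \eqref{eq:inv} at level $k+1$, because $\sigma/2=\beta/\theta_{k+1}$.

Summing \eqref{eq:inv} over $\sigma$, we get
\begin{equation}\label{eq:path}
\Pr[v\mid z]=w(v)\cdot(1+\beta z).
\end{equation}
Let $\bar P=(P_++P_-)/2$. While a bit with $r_+\neq r_-$ is generated, $\beta$ moves from $\beta_{t-1}$ to $\beta^0$ or $\beta^1$. It is a martingale under $w$, just as $\beta_t$ is under $\bar P$, and only one distribution on these two points has mean $\beta_{t-1}$. So the output has distribution $\bar P$ under $w$. By \eqref{eq:path}, the probability of the output $o_{\leq J}$ given $z$ is $\bar P(o_{\leq J})(1+\beta_Jz)=P_z(o_{\leq J})$. This proves (b).

If the final level is $k\geq1$, then $|\beta|$ was equal to $\theta_k/2$ at some time. So in every case $\theta_k^2\leq\theta^2+4\max\beta^2$, where the maximum is over the whole run. Doob's inequality gives $\E_w[\max\beta^2]\leq4\,\E[\beta_J^2]$. By \eqref{eq:path}, the expectation for a fixed $z$ is at most twice the expectation under $w$. This proves (c).
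\end{proof}

\section{Removing the gadgets one at a time}\label{sec:remove}

Here we construct the algorithm of Theorem~\ref{thm:sim}. Give each bit $z_j$ its own independent ladder. We define processes $\pi_n,\pi_{n-1},\dotsc,\pi_0$. On input $z$, the process $\pi_i$ has the following form.
\begin{enumerate}
\item \emph{Setup.} A randomized procedure produces $y_{>i}$. It has access to $z$ only by reading signs, in order, from the ladders $j>i$.
\item \emph{Inputs.} For each $j\leq i$, the pair $x_jy_j$ is drawn independently from $\mu_{z_j}$.
\item \emph{Conversation.} The players produce a transcript of $\pi$. Bob sends his bits as in $\pi$, using $y$. On her turn, Alice makes a \emph{move}. A move is either her next bit, or a request for the next unread sign of some ladder $j>i$. A request is answered publicly, and she then moves again.
\end{enumerate}
The \emph{record} $M^{(i)}$ lists the signs read during the setup, a mark for the end of the setup, and then the bits and signs of the conversation, all in order. Each sign is listed with the index of its ladder. We require that the distribution of Alice's next move is a function of $x_{\leq i}$, $y_{>i}$ and the record so far. In particular, her rule does not refer to $z$.

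The process $\pi_n$ is just $\pi$ run on $\mu_z$. For a fixed $z$, let
\[
A_i=\E\Big[\E[Z_i\mid X_{<i}Y_{\geq i}M^{(i)}]^2\Big]
\]
be the marginal advantage of $\pi_i$ on coordinate $i$. As before, $Z_i$ is uniform and the other bits are fixed as in $z$.

\begin{lemma}\label{lem:step}
Given $\pi_i$ with $i\geq1$, there is a process $\pi_{i-1}$ of the required form such that for every $z$:
\begin{enumerate}
\item[(a)] If the signs of ladder $i$ are deleted from $M^{(i-1)}$, then the result, together with $X_{<i}Y$, has the distribution of $X_{<i}YM^{(i)}$ in $\pi_i$.
\item[(b)] The index $k_i$ of the last sign read from ladder $i$ satisfies $\E[\theta_{k_i}^2]\leq\theta^2+32A_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix the bits $z_j$ for $j\neq i$, and view $\pi_i$ as a source that depends on $z_i$. The source writes down, in binary and in this order,
\[
y_{>i}\text{ and the record of the setup},\qquad y_i,\qquad x_{<i}y_{<i},\qquad\text{the conversation}.
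\]
It omits $x_i$. Its length is bounded because each ladder has $K+1$ signs, and we pad it to a fixed length.

Let us examine the numbers $r_+,r_-$. They are equal for the bits describing the setup, $x_{<i}y_{<i}$, Bob's messages and the answers to requests. Indeed, the conditional distribution of each of these given the past does not involve $x_i$ or $z_i$. For the bits of $y_i$, they are given by the marginals of $\mu_+$ and $\mu_-$.

The remaining bits describe Alice's moves. The only factors of the joint distribution that involve $x_i$ are $\mu_{z_i}(x_iy_i)$ and the probabilities of Alice's moves. So, given $z_i$ and everything written before the current move, the probability of $x_i$ is proportional to
\[
\mu_{z_i}(x_iy_i)\cdot\prod_{\text{earlier moves}}\Pr[\text{that move}\mid x_{\leq i},\,y_{>i},\,\text{the record before it}].
\]
Hence for every bit of a move, both $r_+$ and $r_-$ can be computed from $x_{<i}$, $y_{\geq i}$, the record, and the earlier bits of that move. This is the key point: they do not depend on $y_{<i}$, or on any $z_j$ with $j\neq i$.

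Define $\pi_{i-1}$ by running the sampler of Lemma~\ref{lem:sampler} on this source, with ladder $i$. The new setup runs the old setup, and then uses the sampler to generate $y_i$. The sampler's state at this point is determined by $y_i$ and the signs in the record, so Alice can take it over. In the conversation, she uses it privately to generate the bits of each old move. Whenever it needs another sign, she requests that sign from ladder $i$. When the old move is complete, she makes it.

All other parts of the source are produced as in $\pi_i$, ignoring ladder $i$. By Lemma~\ref{lem:sampler}(a), this is exactly what the sampler would do for them. Alice uses only $x_{<i}$, $y_{\geq i}$, the record and private coins. Nobody else looks at her private coins, so averaging over them gives a rule of the required form.

Part (a) now follows from Lemma~\ref{lem:sampler}(b). The final posterior $\beta_J$ is a function of $X_{<i}Y_{\geq i}M^{(i)}$, since it changes only at the bits of $y_i$ and of Alice's moves. Therefore it equals $\E[Z_i\mid X_{<i}Y_{\geq i}M^{(i)}]$, and the advantage of the source is $A_i$. Part (b) follows from Lemma~\ref{lem:sampler}(c).
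\end{proof}

The process $\pi_0$ draws no inputs, and sees $z$ only through the ladders. By Lemma~\ref{lem:ladder}, it is a noisy query algorithm. Repeated use of Lemma~\ref{lem:step}(a) shows that it produces $y$ and the transcript of $\pi$ with the correct joint distribution. It also shows that $k_i$ has the same distribution in $\pi_0$ as in $\pi_{i-1}$. Setting $A=\sum_iA_i$, we get
\begin{equation}\label{eq:levels}
\sum_i\E[\theta_{k_i}^2]\leq n\theta^2+32A.
\end{equation}
The queries to $z_i$ cost at most $\sum_{k\leq k_i}16\theta_k^2\leq22\,\theta_{k_i}^2$. So the expected total cost is $O(n\theta^2+A)$.

To use ordinary queries instead, answer a noisy query of strength $\gamma$ by reading $z_i$ with probability $\gamma$, and with a uniform sign otherwise. By the Cauchy--Schwarz inequality and \eqref{eq:levels}, the expected number of bits read is at most
\[
\sum_i\E\Big[\sum_{k\leq k_i}4\theta_k\Big]\leq8\sum_i\E[\theta_{k_i}]\leq8\sqrt{n(n\theta^2+32A)}.
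\]
This calculation parallels the bound $\nR(f)=\Omega(\Rdt(f)^2/n)$ of \cite{CKMPSS}. It proves Theorem~\ref{thm:sim}(i), once we exhibit protocols with $\adv(\tau_i)=A_i$.

\section{The information is subadditive}\label{sec:subadd}

In this section we define the protocols $\tau_i$ and prove Theorem~\ref{thm:sim}(ii). Fix $z$.

Encode records with a prefix-free code that uses at most $2$ bits for each bit of $\pi$, one bit for the end of the setup, and $\lceil\log n\rceil+2$ bits for each sign with its index. Every record has length at most
\begin{equation}\label{eq:length}
2C+1+(\lceil\log n\rceil+2)\sum_j(k_j+1)\leq O\big(C+(K+1)n\log n\big).
\end{equation}
We have $k+1\leq4^k=\theta_k^2/\theta^2$, and entropy is at most expected code length. So \eqref{eq:levels} gives
\begin{equation}\label{eq:entropy}
\mathsf H(M^{(0)})\leq O\big(C+(n+A/\theta^2)\log n\big).
\end{equation}

The protocol $\tau_i$ is the embedding of \cite{BBCR}, applied to $\pi_i$. It has the bits $z_j$ for $j\neq i$ built in, and its inputs are $x_i$ and $y_i$.
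\begin{enumerate}
\item The players sample $x_{<i}$ and $y_{>i}$ publicly.
\item Bob privately samples $y_{<i}$ given $x_{<i}$.
\item Alice privately samples the record of the setup and the ladders $j>i$, given $y_{>i}$. She sends the record of the setup.
\item They carry out the conversation of $\pi_i$, with Alice answering her own requests aloud.
\end{enumerate}
The communication is bounded by \eqref{eq:length}. The transcript, including the public coins, is $X_{<i}Y_{>i}M^{(i)}$. Thus $\adv(\tau_i)=A_i$, and
\begin{equation}\label{eq:info}
\I_{z_i}(\tau_i)=\I(M^{(i)}:X_i\mid X_{<i}Y_{\geq i})+\I(M^{(i)}:Y_i\mid X_{\leq i}Y_{>i}),
\end{equation}
where both terms refer to $\pi_i$ run on $z$.

These expressions come from different processes, so we place them in one probability space. Sample $XYM^{(n)}$ from $\pi_n$. Then, for $i=n,\dotsc,1$, extend $M^{(i)}$ to $M^{(i-1)}$ using the conditional distribution in $\pi_{i-1}$ given $X_{<i}YM^{(i)}$. By Lemma~\ref{lem:step}(a) and induction, $X_{\leq i}YM^{(i)}$ is distributed as in $\pi_i$ for every $i$. Moreover $XY\sim\mu_z$, and every $M^{(i)}$ is a function of $M^{(0)}$.

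The coordinates are independent under $\mu_z$. So $X_i$ is independent of $Y_{<i}$ given $X_{<i}Y_{\geq i}$, and $Y_i$ is independent of $X_{>i}$ given $X_{\leq i}Y_{>i}$. Conditioning on these extra variables can therefore only increase the two terms of \eqref{eq:info}. Using the chain rule,
\begin{align*}
\sum_i\I_{z_i}(\tau_i)&\leq\sum_i\I(M^{(0)}:X_i\mid X_{<i}Y)+\sum_i\I(M^{(0)}:Y_i\mid XY_{>i})\\
&=\I(M^{(0)}:X\mid Y)+\I(M^{(0)}:Y\mid X)\\
&\leq2\,\mathsf H(M^{(0)}).
\end{align*}
Together with \eqref{eq:entropy}, this finishes the proof of Theorem~\ref{thm:sim}.

\end{document}
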